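\documentclass[12pt, a4paper]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\spn}[1]{\langle #1\rangle}

\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}

\title{Chern characters and the classification of LQEL manifolds}
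\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We classify LQEL manifolds of type $\delta \ge 3$. Apart from quadrics they are,
  up to isomorphic projection, the linear sections of the Grassmannians of lines, the
  spinor tenfold and the Cayley plane. This proves a conjecture of Ionescu and Russo in
  the whole range of the Divisibility Property, and replaces that property by the
  exact list of possible dimensions.
\end{abstract}

\section{Introduction}
  Russo's Divisibility Property \cite{Russo} says that an $n$-dimensional LQEL manifold
  of type $\delta \ge 3$ satisfies $2^{[(\delta-1)/2]} \mid n-\delta$. Nash \cite{Nash}
  deduced it from a relation in the K-theory of a single quadric. The condition leaves
  $\delta$ unbounded, although the known examples are few. Fu \cite{Fu} asked whether only
  quadrics have $\delta > 8$. Ionescu and Russo \cite{IR} conjectured that QEL manifolds
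  whose Picard group is generated by $\cO(1)$ are linear sections of rational homogeneous
  manifolds. We prove:

  \begin{theorem}\label{main}
    The LQEL manifolds of type $\delta \ge 3$ are the non-singular quadrics of
    dimension $\delta$ and the isomorphic projections of the following varieties:
    \begin{itemize}
      \item non-singular linear sections of codimension $4-\delta$ of $\Gr(2,m)$, $m \ge 5$;
      \item non-singular linear sections of codimension $6-\delta$ of the spinor tenfold
            $\mathbb{S}_{10} \subset \PP^{15}$;
      \item non-singular linear sections of codimension $8-\delta$ of the Cayley plane
            $\mathbb{OP}^2 \subset \PP^{26}$.
    \end{itemize}
  \end{theorem}

  Trivial sections and projections are allowed. Reading off the dimensions gives
  the optimal form of the Divisibility Property:

  \begin{corollary}\label{numbers}
    For $n > \delta \ge 3$, an $n$-dimensional LQEL manifold of type $\delta$ exists if
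    and only if one of the following holds:
    \begin{itemize}
      \item $\delta \in \{3,4\}$ and $n-\delta$ is even;
      \item $\delta \in \{5,6\}$ and $n-\delta \in \{4,8\}$;
      \item $\delta \in \{7,8\}$ and $n-\delta = 8$.
    \end{itemize}
  \end{corollary}

  We assume nothing about the equations of the manifold. We make no claim about
  $\delta \le 2$.

  Our method is to let the quadric vary. The main task is to show that $n-\delta \le 8$
  when the variety of lines through a general point has Picard group generated by $\cO(1)$,
  and it is enough to do so for $\delta = 3$. We correct $\ch_3$ of the manifold by a
  multiple of the cube of the hyperplane class so that it vanishes on the quadrics. It then
  defines a divisor class on the family of all the quadrics. Lefschetz theorems show that
  this class is trivial on any curve of quadrics through a suitable fixed conic. That
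  determines the class on the subfamily we need, and two computations of it disagree when
  $n-\delta > 8$. Finally we recover the manifold from its variety of lines.

\section{LQEL manifolds}
  We work over $\C$. A manifold is a non-singular, irreducible, non-degenerate, proper
  subvariety of projective space. It is \emph{prime} if $\cO(1)$ generates its Picard
  group. We write $h$ for the hyperplane class, $\spn{\cdot}$ for linear span, $\TT_x$ for
  the embedded tangent space, and a hat for the affine cone.

  \begin{definition}
    Let $X \subset \PP^N$ be an $n$-dimensional manifold and let
    $\delta = 2n+1-\dim\Sec(X)$. It is an LQEL manifold of type $\delta$ if two general
    points of $X$ lie on a $\delta$-dimensional quadric contained in $X$. It is a QEL
    manifold if the entry locus of a general point of $\Sec(X)$ is a single such quadric.
  \end{definition}

  We use the following results for $\delta > 0$. The first three are from \cite{Russo},
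  1.2, 1.3, 2.1 and 2.3, and the last is \cite{IR}, Theorem 2.3.
  \begin{itemize}
    \item[(R1)] The quadric through two general points is unique and non-singular, and its
      conics have anticanonical degree $n+\delta$. For general $x$, the projection $\pi_x$
      from $\TT_xX$ contracts the general such quadric through $x$ and has
      $(n-\delta)$-dimensional image. The second fundamental form at $x$ is surjective and
      defines a dominant map to this image.
    \item[(R2)] If $\delta \ge 3$ then $X$ is a prime Fano manifold of index $(n+\delta)/2$.
      The Hilbert scheme $Y \subset \PP^{n-1}$ of lines through a general point is a QEL
      manifold of dimension $(n+\delta)/2-2$ and type $\delta-2$, with $\Sec(Y) = \PP^{n-1}$.
    \item[(R3)] A general hyperplane section is LQEL of type $\delta-1$. An isomorphic
      projection is LQEL of type $\delta$. A QEL manifold whose secant variety fills the
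      ambient space is linearly normal.
    \item[(R4)] For a QEL manifold, the closure of a general fibre of $\pi_x$ is a single
      quadric.
  \end{itemize}

  From now on $X$ is an LQEL manifold of type $\delta \ge 3$ other than a quadric, and
  $n-\delta = 2k > 0$. Fix a general $x \in X$, put $T = \hat\TT_xX/\hat x$, and let
  $B : S^2T \to \nu$ be the second fundamental form. Fix also a general point $y$ of
  $Y \subset \PP(T)$ and let $\ell \subset X$ be the corresponding line.
  Let $L$ be the Hilbert scheme of lines in $Y$ through $y$. It is non-singular because
  $y$ is general.

  \begin{lemma}\label{base}
    \begin{itemize}
      \item[(a)] The base scheme of $B$ equals $Y$ near $y$. In particular, a linear space
        through $y$ on which $B$ vanishes lies in $Y$.
      \item[(b)] The base scheme of the second fundamental form of $Y$ at $y$ is $L$.
      \item[(c)] $H^0(\ell, N_{X|\PP^N}(-3)) = 0$.
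    \end{itemize}
  \end{lemma}
  \begin{proof}[Proof:]
    Let $Q$ be a general quadric through $x$ and let $w = \pi_x(Q)$. On $T_xQ$ the form $B$ is
    non-degenerate with values in $\hat w$. So $\hat w \subset B(y',T)$ for all $y'$ in a
    $(\delta-2)$-dimensional subvariety of $Y$. These pairs $(y',w)$ depend on $2k+\delta-2$
    parameters, while $\dim Y = k+\delta-2$. Hence $B(y,\cdot)$ has rank at least $k+1$.
    This is the codimension of $Y$, which proves (a).

    By (a), $Y$ is cut out near $y$ by quadrics. Their linear parts at $y$ define the tangent
    space, and their quadratic parts restrict on it to the second fundamental form. Together
    these are the equations of $L$, which proves (b).

    The bundle $N_{X|\PP^N}(-1)|_\ell$ is globally generated of degree $k+1$. Each $t \in T$
    gives a section vanishing at $x$ with derivative $-2B(y,t)$. So at least $k+1$ summands
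    have positive degree, and no summand has degree above $1$. This proves (c).
  \end{proof}

  \begin{lemma}\label{residual}
    Let $\Lambda \supset \ell$ be a linear space not contained in $X$, and let
    $Q \subset X$ be a quadric hypersurface of $\Lambda$. Then the scheme $R$ residual to
    $Q$ in $X \cap \Lambda$ is disjoint from $\ell$.
  \end{lemma}
  \begin{proof}[Proof:]
    Take $j$ maximal with $I_R \subset I_\ell^j$. Division by the equation of $Q$ gives a
    non-zero map:
    \begin{align*}
      N^*_{X|\PP^N}|_\ell \to (I_\ell^j/I_\ell^{j+1})(-2) \simeq \textstyle\bigoplus \cO_\ell(-j-2)
    \end{align*}
    By lemma \ref{base}(c), $j = 0$ and the map vanishes nowhere.
  \end{proof}

  Let $\cM$ be the closure, in the Hilbert scheme of $X$, of the family of quadrics in
  (R1). It is irreducible of dimension $4k$. Each member $Q$ is a quadric hypersurface
  in $\spn{Q} \simeq \PP^{\delta+1}$. The next lemma is a holomorphic counterpart of the
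  K-theoretic relation in \cite{Nash}.

  \begin{lemma}\label{general_quadric}
    Let $Q \in \cM$ be general. The map from the family of spans to $\PP^N$ is unramified
    at every point of $\spn{Q} - Q$, and there are exact sequences:
    \begin{gather*}
      0 \to \cO_{\spn{Q}}(-1)^{4k} \to \cO_{\spn{Q}}^{4k} \to \mathcal{G} \to 0\\
      0 \to N_{Q|X}(-1) \to \cO_Q^{4k} \to \mathcal{G} \to 0
    \end{gather*}
    in which $\mathcal{G}$ is a vector bundle on $Q$.
  \end{lemma}
  \begin{proof}[Proof:]
    Write $\spn{Q} = \PP(V)$ and let $z$ be a general point of it. By Terracini's lemma,
    $\TT_z\Sec(X)$ contains $\TT_uX$ for all $u \in Q$. The infinitesimal displacements of
    $\PP(V)$ therefore give a $4k \times 4k$ matrix of linear forms:
    \begin{align*}
      T_Q\cM \otimes \cO(-1) \to (\hat\TT_z\Sec(X)/V) \otimes \cO
    \end{align*}
    It is invertible at $z$, because the spans cover $\Sec(X)$. At $u \in Q$ its image lies in
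    $(\hat\TT_uX+V)/V$, which has dimension at most $2k$. For general $u \in Q$ its rank is
    $2k$, because the quadrics cover $X$.

    So the determinant is the $2k$-th power of the equation of $Q$. The cokernel is
    Cohen--Macaulay and is generically annihilated by that equation, so it is a vector
    bundle on $Q$. The rank is thus $2k$ at all points of $Q$, and the image there is
    $N_{Q|X}(-1)$.
  \end{proof}

  Consider the reduced conics in $X$ whose components are free and whose plane is not
  contained in $X$. They form a non-singular open subset of the Hilbert scheme. Let $\cI$ be
  the set of pairs $(Q,c)$ with $Q \in \cM$ and $c \subset Q$ such a conic. Since
  $c = Q \cap \spn{c}$, this is an open subset of a Grassmann bundle over $\cM$. It therefore
  maps to a single connected component $\cC$ of the space of these conics.

  \begin{lemma}\label{conics}
    The map $\psi : \cI \to \cC$ is projective and birational. If $Q$ is general and
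    $(Q,c) \in \cI$, then $Q$ is the only member of $\cM$ containing $c$.
  \end{lemma}
  \begin{proof}[Proof:]
    The set $\cI$ is closed in $\cM \times \cC$. Both $\cI$ and $\cC$ have dimension
    $2n+\delta-3$, and $\psi$ is generically injective by (R1). For general $Q$, lemma
    \ref{general_quadric} applied at a point of $\spn{c} - X$ shows that $(Q,c)$ is isolated
    in its fibre. The fibres are connected by Zariski's main theorem.
  \end{proof}

\section{The variety of lines}\label{lines_section}
  In this section and the next two we work towards a contradiction from the assumption:
  \begin{align}\label{assumption}
    \delta = 3, \qquad \mbox{$Y$ is prime}, \qquad k > 4
  \end{align}
  Thus $Y \subset \PP^{2k+2}$ has dimension $k+1$ and type $1$. Its conics have
  anticanonical degree $k+2$. So $k = 2r$ with $r \ge 3$, and $Y$ has index $r+1$.

  By (R4), the general fibre of $\pi_y : Y \dashrightarrow \PP^k$ is a conic through $y$.
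  The second fundamental form of $Y$ at $y$ is therefore a Cremona transformation of $\PP^k$.
  Its base scheme $L$ has pure dimension $s = r-1 \ge 2$. Blowing up $L$ gives a
  birational morphism $\phi : P \to \PP^k$. We write $A$ for the hyperplane class of the
  target and for its pull-backs. On $P$ we have $A = 2h-E_L$, where $E_L$ is the exceptional
  divisor. The next lemma follows the ideas of Ein and Shepherd-Barron \cite{ESB}.

  \begin{lemma}\label{cremona}
    The variety $L$ is irreducible. A general secant line of $L$ is a whole fibre of $\phi$,
    and the images of these lines fill out a subvariety of codimension two. If $\sigma$ is
    the preimage of a general line, then $h\cdot\sigma = r+1$ and $E_L\cdot\sigma = 2r+1$.
  \end{lemma}
  \begin{proof}[Proof:]
    A line meeting $L$ in a scheme of length three lies in $L$. Suppose that $L$ is reducible.
    The join of two components is a hypersurface, so there is no third component. The
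    secant variety of each component misses the other, so it has dimension at most $s+1$.
    Each component is then a linear space or a quadric, and:
    \begin{align*}
      h^0(I_L(2)) \ge \tbinom{2s+4}{2} - 2\tbinom{s+3}{2} + 2 = s^2+2s+2 > k+1
    \end{align*}
    But $h^0(I_L(2)) = h^0(P,A) = k+1$, as $\phi$ is birational.

    So $P$ has Picard number two and $\phi$ has a single exceptional divisor. The
    relative canonical class $(2r+1)h-(r+1)E_L$ is primitive, so this divisor has
    discrepancy one. Its image therefore has codimension two, and its general fibre is a
    rational curve of anticanonical degree one. As $-K_P = h+rA$, this fibre is a line meeting
    $L$ twice. There is a $2s$-dimensional family of them, so they include the general secant.
    The last statement holds because $A\cdot\sigma = 1$ and $\sigma$ misses the exceptional
    divisor.
  \end{proof}

  Let $C_y \subset Y$ be the union of the lines through $y$. We have
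  $\pi_y(y') = [B(y,y')]$, and by lemma \ref{base}(a) this is defined exactly on $Y - C_y$.
  Blow up $y$ and then the strict transform of $C_y$, which is a $\PP^1$-bundle over $L$.
  Call the result $\tilde Y$. Its two exceptional divisors are $P$ and a divisor $E_C$.

  \begin{lemma}\label{projection}
    The map $\pi_y$ extends to a morphism $\tilde Y \to \PP^k$. No divisor of $Y$ has
    image of codimension two or more. The preimage $S \subset \tilde Y$ of a general line
    is a conic bundle with no fibre mapping into $C_y$, and:
    \begin{align}\label{number}
      \left(\ch_2(Y) + \tfrac12 h^2\right)\cdot S = -\tfrac{1}{2}(r-2)
    \end{align}
  \end{lemma}
  \begin{proof}[Proof:]
    A line through $y$ has normal bundle $\cO(1)^s \oplus \cO^{r+1}$ in $Y$. After blowing up
    $y$, the normal bundle of the cone restricts to $\cO(-1)^{r+1}$ on this line. The line
    bundle defining $\pi_y$ restricts to $\cO(-1)$. The normal derivative of our linear system
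    is therefore constant along the line. It is injective over $y$ by lemma \ref{base}(b).
    So the base scheme is the cone, we obtain a morphism with $A = h-2P-E_C$, and on $E_C$
    this morphism factors through the natural $\PP^1$-bundle $E_C \to E_L$.

    By Bertini's theorem $S$ is non-singular. It has the section $\sigma = P \cap S$, with
    $\sigma^2 = -(r+1)$. The divisor $E_C \cap S$ consists of $2r+1$ lines $l_i$, in distinct
    fibres. In a reducible fibre, the component meeting $\sigma$ is a line through $y$, so it
    is one of the $l_i$. Hence there are exactly $2r+1$ singular fibres, and $l_i^2 = -1$.

    Suppose a divisor of $Y$ has image of codimension at least two. Its strict transform
    misses $S$, so it has degree zero on a general fibre, on $l_1$ and on $\sigma$. These
    three curves are independent against the basis $A, P, E_C$ of the Picard group. The
    divisor is thus numerically trivial, which is absurd.

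    Blowing up a centre of codimension $e$ with normal bundle $N$ and exceptional divisor $E$
    adds $\frac{e+1}{2}E^2 - E\,c_1(N)$ to $\ch_2$. This is Grothendieck--Riemann--Roch for the
    cokernel $N/\cO_E(E)$ of the differential. Therefore:
    \begin{align*}
      \ch_2(\tilde Y)\cdot S = \ch_2(Y)\cdot S - (r+1)^2 - \tfrac{r+2}{2}(2r+1) + (r+1)(2r+1)
    \end{align*}
    The normal bundle of $S$ is pulled back from a line, so the left side equals
    $\ch_2(S) = -\frac32(2r+1)$. Hence $\ch_2(Y)\cdot S = -\frac12(3r+1)$. Finally
    $h^2\cdot S = h\cdot(A+2\sigma+\sum l_i) = 2r+3$.
  \end{proof}

  The class in \eqref{number} comes from $X$. For $\alpha \in H^{2j}(X,\Q)$, define
  $\alpha' \in H^{2j-2}(Y,\Q)$ by integrating along the lines through $x$. Its value on a
  cycle is the value of $\alpha$ on the cone over that cycle. Araujo and Castravet
  (\cite{AC}, Proposition 1.3) show that, with $d = \dim Y$:
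  \begin{align}
    c_1(Y) &= \ch_2(X)' + \tfrac d2 h\label{AC1}\\
    \ch_2(Y) &= \ch_3(X)' + \tfrac12\left(c_1(Y)-\tfrac d2 h\right)h + \tfrac{d-4}{12}h^2\label{AC2}
  \end{align}
  These formulae hold for the lines through a general point of any manifold.

  \begin{lemma}\label{gamma}
    The class $\gamma = \ch_3(X) + \frac{r+3}{6}h^3$ satisfies $\gamma\cdot Q = 0$ for
    $Q \in \cM$, and $\gamma' = \ch_2(Y) + \frac12h^2$.
  \end{lemma}
  \begin{proof}[Proof:]
    Let $Q$ be general. The Gysin map from $Q$ to $\PP^4$ is injective on rational cohomology,
    so lemma \ref{general_quadric} gives:
    \begin{align*}
      \ch(N_{Q|X}) = \frac{4k}{1+e^{-h}} = 4r + 2rh - \tfrac r6h^3
    \end{align*}
    Since $\ch_3(Q) = -\frac12h^3$, the first claim follows. With $d = 2r+1$ and
    $c_1(Y) = (r+1)h$, formula \eqref{AC2} reads $\ch_3(X)' = \ch_2(Y) - \frac r6h^2$.
    This gives the second.
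  \end{proof}

\section{Quadrics through a conic}
  Let $\Gamma \to \cM$ be a complete curve, which we normalize whenever convenient. Let
  $P_\Gamma$ be the $\PP^4$-bundle of spans over it and $Z_\Gamma \subset P_\Gamma$ the
  family of quadrics. Integrating $\gamma h$ over the quadrics gives a class
  $\beta \in H^2(\cM,\Q)$ with:
  \begin{align}\label{beta}
    \beta\cdot\Gamma = \gamma\cdot h\cdot Z_\Gamma
  \end{align}
  As $\gamma\cdot Q = 0$, we may replace $h$ here by the class of any subbundle of
  hyperplanes in $P_\Gamma$. The heart of the paper is the following:

  \begin{proposition}\label{key}
    Let $y' \in Y - C_y$, let $\ell'$ be the corresponding line and let $c = \ell \cup \ell'$.
    If every quadric of $\Gamma$ contains $c$ then $\beta\cdot\Gamma = 0$.
  \end{proposition}
  \begin{proof}[Proof:]
    The lines $\ell, \ell'$ are free and their plane is not in $X$, so $c \in \cC$. Pull $\cI$
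    back to a resolution of $\cM$, fixed before choosing $x$ and $y$. Shrink $\cC$ around $c$
    so that the image of every exceptional divisor of $\psi$ contains $c$. By lemma
    \ref{negativity}, it is enough to cover each exceptional divisor $\cE$ by contracted curves
    on which $\beta$ vanishes.

    By lemma \ref{conics}, $\cE$ is the preimage of a divisor in the resolution. If that
    divisor is contracted in $\cM$ there is nothing to prove. So let its image be a divisor
    $\cD \subset \cM$. Take a general $Q \in \cD$ and a general line and plane
    $\lambda \subset \Pi \subset \spn{Q} = \PP(V)$. Then $Q$ is reduced, and:
    \begin{align}\label{no_cubic}
      \mbox{$X \cap \spn{Q}$ contains no hypersurface of $\spn{Q}$ of degree above two}
    \end{align}
    Indeed, otherwise $X \cap \spn{c}$ would contain a plane curve of degree above two, by
    specialization. The curve residual to $c$ would meet $\ell$, contrary to lemma
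    \ref{residual}.

    For $\Lambda = \lambda$ or $\Pi$, let $\Phi(\Lambda)$ be the irreducible component through
    $Q$ of $\{Q' \in \cD \mid \Lambda \subset \spn{Q'}\}$. It is unique by generic smoothness.
    Let $G(\Lambda)$ be the union of the spans of its members. This is a cone whose vertex
    contains $\Lambda$. Since $\Lambda \not\subset X$, the quadric $Q' \cap \Lambda$ is
    constant on $\Phi(\Lambda)$. So $\Phi(\Pi)$ is contracted by $\psi$, and it has positive
    dimension because $\cE$ is exceptional. We must find a curve
    $\Gamma \subset \Phi(\Pi)$ through $Q$ with $\beta\cdot\Gamma = 0$.

    A $\PP^4$ not contained in $X$ contains only finitely many members of $\cM$. So
    $\dim G(\Pi) \ge 5$. Also $G(\Pi) \subset G(\lambda)$, and a general point of $\Pi$ is a
    general point of $G(\lambda)$. In particular:
    \begin{align}\label{vertex}
      \mbox{if the vertex of $G(\lambda)$ contains $\Pi$, then $G(\lambda)$ is linear}
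    \end{align}

    We shall twice use the following \emph{hypersurface criterion}. Suppose that the quadrics
    of $\Phi(\Pi)$ lie in some $D \subset X$ which is a hypersurface in a linear space. By
    \eqref{no_cubic}, $D$ is a quadric, and $Z_\Gamma$ is its pull-back to $P_\Gamma$. In the
    linear space, $h\cdot P_\Gamma$ is rationally equivalent to a multiple of $\spn{Q}$. So in
    $D$, the cycle $h\cdot Z_\Gamma$ is equivalent to a multiple of $Q$, and
    $\beta\cdot\Gamma = 0$.

    \medskip\noindent\emph{Case 1: $G(\lambda)$ or $G(\Pi)$ is linear.}
    Scale the equations of the quadrics in the corresponding family to take the same value at
    a point of $\lambda - X$. They then form a section of $\cO(2)$ on the family of spans. This
    section descends to the Stein factorization, which is finite over the linear space. So
    the quadrics sweep out a hypersurface, and the criterion applies.

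    In the other cases $\dim G(\lambda) \ge 6$, by \eqref{vertex}.

    \medskip\noindent\emph{Case 2: neither is linear, and $\dim G(\lambda) = 6$.}
    Projecting from $\lambda$ gives a fourfold $G(\lambda)/\lambda$ with a two-dimensional
    family of lines through a general point. These sweep out the non-linear cone
    $G(\Pi)/\lambda$. By a theorem of B.~Segre (see \cite{Rogora}), a $d$-fold containing a
    $(2d-3)$-dimensional family of lines is linear, a one-parameter union of $(d-1)$-planes,
    or a quadric. As our cone is not linear, the fourfold is a quadric of rank $5$ or $6$.

    If the rank is $5$, all its planes pass through its vertex. The spans in $\Phi(\Pi)$ then
    share a hyperplane, on which the quadrics cut a fixed surface. Using this hyperplane in
    \eqref{beta} gives $\beta\cdot\Gamma = 0$.

    So let the rank be $6$. By \eqref{no_cubic}, $\Phi(\lambda)$ is birational to one of the two
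    families of planes of the quadric, and $\Phi(\Pi)$ is a curve. Hence $\psi(\cE)$ has
    codimension two in $\cC$.

    We claim that $Q$ is irreducible. Suppose instead that $Q = P_1 \cup P_2$. Then $\psi(\cE)$
    is a divisor in the variety of line pairs. So it gives a divisor, through our triple, in
    the variety of triples $(x,y,y')$. Since $(x,y)$ is general, this divisor dominates the
    variety of pairs $(x,y)$. For a general pair it thus cuts out a divisor in $Y$. That divisor
    is covered by planes $P_2/x$, where $\ell \subset P_1$ and $x \in P_1 \cap P_2$. Each such
    plane is contracted by $\pi_y$, since on $V/\hat x$ all components of $B$ are multiples of the
    equation of $Q$. This contradicts lemma \ref{projection}.

    We now assemble the $G(\lambda)$, for fixed $Q$ and varying $\lambda$, into one quadric.
    Choose a complement $V'$ of $V$ in $\C^{N+1}$. The quadric $G(\lambda)$ contains $\PP(V)$
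    and has vertex $\lambda$, so:
    \begin{align*}
      \hat G(\lambda) = \{v + w_\lambda(\xi) \mid v \in V,\ \xi \in \lambda^\perp,\
      \xi(v) = a_\lambda(\xi)\}
    \end{align*}
    Here $w_\lambda$ is an injective linear map from $\lambda^\perp \subset V^*$ to $V'$, and
    $a_\lambda$ is a quadratic form. The pair $(w_\lambda,a_\lambda)$ is unique up to a common
    scalar. The subvariety $G(\Pi)$ is given by $\xi \in \Pi^\perp$.

    For fixed $\xi \in \Pi^\perp$, consider the space
    $\{v + t\,w_\lambda(\xi) \mid \xi(v) = t\,a_\lambda(\xi)\}$. It is the unique $\PP^4$ in
    $G(\Pi)$, other than $\PP(V)$, that contains the hyperplane $\xi = 0$ of $\PP(V)$. It is
    therefore the same for two general coplanar lines in that hyperplane, and so it depends
    only on $\xi$. Thus $[w_\lambda(\xi)]$ is a rational function of $[\xi]$ that is linear on
    general planes. After rescaling, $w_\lambda$ is the restriction of one linear map
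    $w : V^* \to V'$, of rank at least $3$. In the same way $a_\lambda$ is the restriction of
    one quadratic form $a$.

    Let $K \subset \PP(V \oplus V^*)$ be the non-singular eight-dimensional quadric
    $\xi(v) = a(\xi)$. The linear map $(v,\xi) \mapsto v+w(\xi)$ identifies
    $K \cap \{\xi \in \lambda^\perp\}$ with $G(\lambda)$. As in case 1, the equations of the
    quadrics of $\Phi(\lambda)$ descend to a section of $\cO(2)$ on the normal variety
    $G(\lambda)$. We scale it to extend a fixed equation of $Q$. These sections agree on the
    $G(\Pi)$, so they define a rational section of $\cO_K(2)$. It has no poles, since a polar
    divisor would be ample and would give a pole on a general $G(\lambda)$.

    Its zero divisor $D$ is integral, since every component is a Cartier divisor and
    $D \cap \PP(V) = Q$. The image $\bar D$ of $D$ lies in $X$ and contains the quadrics of
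    $\Phi(\Pi)$. Moreover $D$ is not a cone, as a cone in $K$ lies in a hyperplane. There are
    three possibilities:
    \begin{itemize}
      \item $w$ has rank $5$, and $\bar D$ is a complete intersection of two quadrics in $\PP^9$;
      \item $w$ has rank $4$, and $\bar D$ is a hypersurface in $\PP^8$;
      \item $w$ has rank $3$, and $\bar D \subset \PP^7$ is the projection of a hypersurface of
        $\PP^8$ from a point.
    \end{itemize}
    In the third, $\bar D$ does not contain $\spn{Q}$, so it is a hypersurface and the criterion
    applies. In the first two, $\bar D$ is a seven-dimensional complete intersection. Whatever its
    singularities, the Lefschetz theorem gives $H^6(\bar D,\Q) = \Q h^3$. Since
    $\gamma\cdot Q = 0$ we get $\gamma|_{\bar D} = 0$, and so $\beta\cdot\Gamma = 0$.

    \medskip\noindent\emph{Case 3: neither is linear, and $\dim G(\lambda) \ge 7$.}
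    Let $\cB$ be the variety of all triples $b = (Q,\Pi,z)$ with $Q \in \cD$ and
    $z \in \Pi \subset \spn{Q}$. Let $\cW$ be the closure of the set of $(b,\lambda,Q')$ with
    $b$ general, $\lambda$ a general line of $\Pi$ through $z$, and $Q' \in \Phi(\lambda)$.
    Both are irreducible and projective. Let $\cP \to \cW$ be the bundle of spans $\spn{Q'}$,
    and take the Stein factorization:
    \begin{align*}
      \cP \to \cF \to \cB \times \PP^N
    \end{align*}
    By \eqref{vertex}, $G(\lambda)$ moves when $\lambda$ moves in its pencil. So the general
    fibre of $\cF \to \cB$ has dimension at least $8$, and hence so does every component of
    every fibre.

    Choose $Q_0 \in \cD$ containing $c$ and a point $z_0 \in \ell - \{x\}$. Put
    $b_0 = (Q_0,\spn{c},z_0)$. By lemma \ref{residual}, $\ell$ is the only line of $\spn{c}$
    through $z_0$ that lies in $X$.

    We construct a section of $\cO(2)$ on $\cF$ near $b_0$. Fix an equation $q$ of $Q$
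    depending regularly on $b$, and let $q'$ be an equation of $Q'$. A local equation $f$ of $X$
    at $z_0$ restricts to $qg$ on $\spn{Q}$ and to $q'g'$ on $\spn{Q'}$, where $g$ and $g'$
    are regular. By lemma \ref{residual} we can choose $f$ with $g(z_0) \ne 0$ at $b_0$. Put:
    \begin{align*}
      u = g'(z)/g(z), \qquad q^\sharp = uq'
    \end{align*}
    Then $q^\sharp$ is regular and independent of the choice of $q'$, so it descends to $\cF$.

    At a general point of $\cW$ the forms $q$ and $q'$ are proportional on $\lambda$. It follows,
    there and by continuity everywhere, that $q^\sharp = q$ on $\lambda$, and that $g' = ug$ on
    $\lambda$ for every local equation of $X$. Suppose $u = 0$ at a point over $b_0$. Then
    $\lambda = \ell$ and every $g'$ vanishes on $\ell$, so $\spn{Q'} \subset X$ by lemma
    \ref{residual}. Conversely, $\spn{Q'} \subset X$ forces $u = 0$. In particular, the zero
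    set of $q^\sharp$ in $\cF_{b_0}$ maps into $X$. Its complement is affine.

    Next we find a point $(b_0,\ell,Q') \in \cW$ and a plane $\Pi_1$ with
    $\ell \subset \Pi_1 \subset \spn{Q'}$ on which $q^\sharp$ vanishes. The fibre of $\cW$ over
    $(b_0,\ell)$ contains a complete curve. If $u$ vanishes somewhere on it, any plane through
    $\ell$ will do there. Otherwise the spans vary along the curve, so the discriminant of
    $q^\sharp$ has positive degree and some $Q' \supset \ell$ is singular. Every line on a
    singular quadric threefold lies in one of its planes.

    The tuples $(b,\lambda,Q',\Pi')$ with $\lambda \subset \Pi' \subset \spn{Q'}$ form a
    $\PP^2$-bundle over $\cW$. For a general tuple, the pair $(Q',\Pi')$ is a general point of
    $\cE$. A curve $\Gamma \subset \Phi(\Pi')$ through $Q'$ is then a curve in $\cW$ with
    $(b,\lambda)$ fixed. Specialize the tuple to the one just found. The curves specialize to a
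    connected cycle over $(b_0,\ell)$, along which all spans contain $\Pi_1$ and
    $q^\sharp|_{\Pi_1} = 0$. It is enough to show $\beta\cdot\Gamma_0 = 0$ for each component
    $\Gamma_0$ of this cycle.

    The bundle $P_{\Gamma_0}$ maps to a component of $\cF_{b_0}$. By lemma \ref{lefschetz}, the
    pull-back of $\gamma$ to $\{q^\sharp = 0\}$ extends to a class $a_0h^3 + a_1h^2e$ on
    $P_{\Gamma_0}$, where $e$ is the class of a fibre. Evaluating on a quadric gives $a_0 = 0$.
    The threefold $\Pi_1 \times \Gamma_0$ lies in $\{q^\sharp = 0\}$ and maps to a surface in $X$,
    so evaluating on it gives $a_1 = 0$. Thus $\gamma$ vanishes on $Z_{\Gamma_0}$, as required.
  \end{proof}

\section{The dimension bound}
  \begin{proposition}\label{bound}
    If $\delta \ge 3$ and $Y$ is prime, then $k \le 4$.
  \end{proposition}
  \begin{proof}[Proof:]
    Suppose $k > 4$. Passing to a general linear section of $X$, we may take $\delta = 3$. This
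    leaves $k$ unchanged and replaces $Y$ by a general linear section, which is prime by the
    Lefschetz theorem. So \eqref{assumption} holds.

    Let $M \subset \Gr(3,T) \times \PP^k$ be the closure of the set of pairs $(U,w)$ where $w$ is
    general and $\PP(U)$ is the plane of the conic $\pi_y^{-1}(w)$. We have $B(U,U) \subset \hat w$.
    So $B$ defines a section $q$ of $\cO(2h-A)$ on the bundle of planes over $M$. Its zero scheme
    maps into $Y$. Indeed, the fibre is a limit of conics if $q|_U \ne 0$, and otherwise lemma
    \ref{base}(a) applies. Integrating $\gamma'$ over this zero divisor gives a class
    $\eta \in H^2(M,\Q)$. Let $M^\circ$ be the open set where $q|_U \ne 0$.

    \medskip\noindent\emph{Step 1: if the conics of a curve $\Gamma \subset M$ all pass through
    a point $y' \notin C_y$, then $A\cdot\Gamma = \eta\cdot\Gamma = 0$.}
    Such a curve lies in $M^\circ$, and $w = \pi_y(y')$ is constant on it. The general conic of $M$
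    is the variety of lines through $x$ in a member of $\cM$ (\cite{Russo}, proof of
    Theorem 2.3). Taking limits, a finite cover of $\Gamma$ maps to $\cM$ so that each quadric
    contains the cone over the corresponding conic. This cone is the section of the quadric by the
    $\PP^3$ lying over $\PP(U)$, since that $\PP^3$ is not in $X$. So
    $\eta\cdot\Gamma = \beta\cdot\Gamma$ by \eqref{beta}. This vanishes by proposition \ref{key}.

    \medskip\noindent\emph{Step 2: every complete curve $\Gamma \subset M^\circ$ satisfies}
    \begin{align}\label{slope}
      \eta\cdot\Gamma = -\tfrac12(r-2)\,A\cdot\Gamma
    \end{align}
    On a resolution $\tilde M$ write $\eta = aA + \sum n_iD_i$, where the $D_i$ are the
    exceptional divisors over $\PP^k$. Evaluating over a general line gives $a = -\frac12(r-2)$,
    by \eqref{number} and lemma \ref{gamma}.

    Resolve the main component of the family of conics over $\tilde M$. It maps birationally to
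    $Y$. Over $Y - C_y$, the pull-back of $\sum n_iD_i$ is exceptional by lemma \ref{projection},
    and it is numerically trivial on fibres by step 1. By the negativity lemma
    (\cite{KM}, Lemma 3.39) it vanishes there. So $n_i = 0$ unless $U \subset \hat\TT_yY$ along
    $D_i$.

    At a point of $M^\circ$ with $U \subset \hat\TT_yY$, the line $\PP(U/\hat y)$ is a secant or
    tangent of $L$, and it determines $w$. Such points form a set of dimension at most $2s = k-2$.
    So the remaining $D_i$ are exceptional over $M^\circ$. As $\eta - aA$ is pulled back from
    $M$, the negativity lemma shows that $\sum n_iD_i$ vanishes over $M^\circ$. This proves
    \eqref{slope}.

    \medskip\noindent\emph{Step 3: every secant or tangent line of $L$ that is not contained in
    $L$ is $\PP(U/\hat y)$ for a point of $M^\circ$.}
    It is enough to treat a general secant, which is a fibre $\phi^{-1}(w)$ by lemma \ref{cremona}.
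    By continuity, each point $z$ of this fibre lies in $\PP(U/\hat y)$ for some $(U,w) \in M$.
    Take $z \notin L$. If $U \subset \hat\TT_yY$, then $\PP(U/\hat y)$ is contracted to $w$, so it is
    our secant. Otherwise $U$ gives a non-singular conic with tangent direction $z$ at $y$, which
    $\pi_y$ contracts to $w$. If this happened for every $z$, these conics would sweep out a
    surface. As $w$ varies they would sweep out a divisor of $Y$ with image of codimension two.
    Lemma \ref{projection} forbids this.

    \medskip\noindent\emph{Step 4: some complete curve $\Gamma \subset M^\circ$ has
    $\eta\cdot\Gamma \ge 0$ and $A\cdot\Gamma > 0$.}
    Since $r \ge 3$, this will contradict \eqref{slope}. Let $p \in L$ be general.

    Suppose first that the lines of $L$ through $p$ form a set of codimension at least two in
    $\PP(T_pL) \simeq \PP^{s-1}$, possibly empty. A general pencil of tangent lines at $p$ then
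    gives a curve $\Gamma \subset M^\circ$ with $A\cdot\Gamma = 2$. All its conics are supported on
    the single line of $Y$ corresponding to $p$, so $\eta\cdot\Gamma = 0$.

    Otherwise $L$ is covered by lines $l$ with $-K_L\cdot l \ge s$. Take $l$ general. No line of
    $L$ joins $p$ to $l$. If one did, $\phi$ would contract the plane $\spn{p,l}$, which contains
    a general secant, contrary to lemma \ref{cremona}. So the secants from $p$ to $l$ give a curve
    $\Gamma \subset M^\circ$ with $A\cdot\Gamma = 1$. Its conics consist of a fixed line and a line
    sweeping out the plane of $Y$ over $l$. Formula \eqref{AC1}, applied to $Y$ and $L$, gives:
    \begin{align*}
      \eta\cdot\Gamma = -K_L\cdot l - \tfrac s2 + \tfrac12 > 0
    \end{align*}
    This completes the proof.
  \end{proof}

\section{The classification}
  We now drop assumption \eqref{assumption}. Each homogeneous variety $G$ in theorem
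  \ref{main} has the following standard description (see \cite{Zak}, Chapter III, and \cite{LM}).
  Let $\Sigma \subset \PP(E)$ be its variety of lines through a point. It is arithmetically
  Cohen--Macaulay and its ideal is generated by quadrics. Let $b : S^2E \to R$ be given by a basis of
  these quadrics. Then $G \subset \PP(\C \oplus E \oplus R)$ is the closure of the set of points
  $[1 : e : b(e,e)]$. The quadrics map $\PP(E)$ onto a variety $W \subset \PP(R)$. They identify the
  blow-up of $\PP(E)$ along $\Sigma$ with $\PP(\mathcal{S})$, for a subbundle
  $\mathcal{S} \subset E \otimes \cO_W$:
  \begin{center}
  \begin{tabular}{ccccc}
    $G$ & $\Sigma$ & $W$ & $\mathcal{S}$ & rank of $\mathcal{S}$\\ \hline
    $\Gr(2,j+3)$, $j \ge 2$ & $\PP^1 \times \PP^j$ & $\Gr(2,j+1)$ & $\C^2 \otimes$ tautological & $4$\\
    $\mathbb{S}_{10}$ & $\Gr(2,5)$ & $\PP^4$ & $\Omega^2(2)$ & $6$\\
    $\mathbb{OP}^2$ & $\mathbb{S}_{10}$ & quadric in $\PP^9$ & spinor & $8$
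  \end{tabular}
  \end{center}
  In each case $\mathcal{S}(1) \simeq \mathcal{S}^*$, and Bott's theorem gives
  $H^0(\mathcal{S}^*) = E^*$ and $H^1(\mathcal{S}(1)) = 0$.

  \begin{proposition}\label{recognition}
    If $Y \subset \PP(T)$ is a transverse linear section of $\Sigma$, then $X$ is an isomorphic
    projection of a non-singular linear section of $G$ of the same codimension.
  \end{proposition}
  \begin{proof}[Proof:]
    Regard $T$ as a subspace of $E$. The quadrics containing $Y$ are restrictions of those
    containing $\Sigma$. So $B = \rho \circ b$ for a surjection $\rho : R \to \nu$. Comparing
    codimensions gives $\dim W = 2k$. Thus $U_w = \mathcal{S}_w \cap T$ has dimension $\delta$
    outside the locus $J \subset W$ where $\mathcal{S}_w + T \ne E$.

    The blow-up of $\PP(T)$ along $Y$ has fibres $\PP(U_w)$ over $W$. It has Picard number two, so
    none of its divisors has image of codimension two or more. Hence $J$ has codimension at
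    least three. The exceptional divisor dominates $W$, so $b|_{U_w} \ne 0$ outside codimension
    two. Also $\rho(\hat w) \ne 0$ outside codimension two, since $W$ has Picard group generated
    by $\cO(1)$ and $\dim\nu \ge 2$.

    \medskip\noindent\emph{The quadrics through $x$.}
    Let $Q$ be a general quadric through $x$. Its lines through $x$ lie in $Y$, so $b$ maps
    $S^2T_xQ$ onto a line $\hat w$, with $\pi_x(Q) = \rho(w)$. By (R1), $w$ is general in $W$,
    and so $T_xQ = U_w$. The point $w$ determines the lines of $Q$ through $x$. By lemma
    \ref{conics} it therefore determines $Q$. We obtain a rational map $w \mapsto Q_w$ from
    $W$ to $\cM$. Let $W^\circ$ be its domain with the three loci above removed. The complement
    of $W^\circ$ has codimension at least two.

    For $w \in W^\circ$ write $\spn{Q_w} = \PP(V_w)$. By continuity $T_xQ_w \supset U_w$. Suppose
    that $Q_w$ is singular at $x$. It is then a cone over a quadric hypersurface of
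    $\PP(V_w/\hat x)$, which is a subscheme of $Y$. So $b$ maps $S^2(V_w/\hat x)$ onto $\hat w$.
    This forces $V_w/\hat x \subset U_w$, which is impossible for reasons of dimension. Hence
    $Q_w$ is non-singular at $x$, with tangent space $U_w$. As $B|_{U_w} \ne 0$, the image of
    $V_w$ in $\nu$ is the line $\rho(\hat w)$.

    \medskip\noindent\emph{Their spans.}
    Split $\C^{N+1} = \C \oplus T \oplus \nu$, so that near $x$ the manifold $X$ is the graph
    of $B(t,t)$ plus terms of higher order. Then:
    \begin{align*}
      V_w = \{(x_0,t,\rho(v)) \mid v \in \hat w,\ t \equiv \tau_w(v) \bmod U_w\}
    \end{align*}
    for a linear map $\tau_w : \hat w \to T/U_w = E/\mathcal{S}_w$. These maps form a section of
    $(E/\mathcal{S})(1)$ on $W^\circ$, which extends to $W$. Since $H^1(\mathcal{S}(1)) = 0$, it
    comes from a linear map $\mu : R \to E$. Put $e = t-\mu(v)$. We can then identify $V_w$ with
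    the following subspace of $\C \oplus T \oplus R$:
    \begin{align*}
      \{(x_0,t,v) \mid v \in \hat w,\ e \in \mathcal{S}_w\}
    \end{align*}

    \medskip\noindent\emph{Their equations.}
    Comparing second fundamental forms at $x$, the equation of $Q_w$ can be written uniquely as:
    \begin{align}\label{equation_Qw}
      (x_0 + \theta_w(e,v))\,v = b(e,e)
    \end{align}
    where $\theta_w$ is a linear form on $\mathcal{K}_w = V_w/\hat x$. On $W - J$ these spaces form
    a bundle, with an exact sequence:
    \begin{align*}
      0 \to (E/T)^* \otimes \cO \to \mathcal{S}^* \oplus \cO(1) \to \mathcal{K}^* \to 0
    \end{align*}
    The section $\theta$ extends to $W - J$. Since $J$ has codimension at least three,
    $H^1(W-J,\cO) = H^1(W,\cO) = 0$. So $\theta$ comes from a linear form on $E \oplus R$.

    Embed $\C \oplus T \oplus R$ in $\C \oplus E \oplus R$ by
    $(x_0,t,v) \mapsto (x_0+\theta(e,v),e,v)$, and let $X'$ be the resulting linear section of $G$.
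    By \eqref{equation_Qw} it contains a lift of each $Q_w$.

    \medskip\noindent\emph{Comparison of $X$ and $X'$.}
    Every component of $X'$ has dimension at least $n$. The part where $v = 0$ is the cone over
    $Y$, of dimension less than $n$. The rest maps to $W$, and each non-empty fibre is an affine
    space of dimension $\dim U_w$. Over $W - J$ this is an affine bundle of dimension $n$.
    Over $J$ the dimension is at most $n-1$, since the $\PP(U_w)$ with $w \in J$ fill a proper
    subset of the blow-up of $\PP(T)$. So $X'$ is irreducible of dimension $n$. It is
    Cohen--Macaulay and non-singular at $x$, hence reduced.

    Lifting the $Q_w$ gives a birational map $\chi : X \dashrightarrow X'$, inverse to the
    projection defined by $\rho$. Near $x$ both varieties are graphs over $T$, so $\chi$ is regular
    at $x$. A general conic through $x$ in a general $Q_w$ is very free, and its general
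    deformation fixing $x$ again lies in some $Q_w$. It therefore avoids the indeterminacy locus
    of $\chi$ (\cite{Kollar}, II.3.7). Its image is a conic. Since $X$ is prime, $\chi$ is given by
    sections of $\cO_X(1)$, and these include the original coordinates. So $\chi$ is an embedding
    onto $X'$.
  \end{proof}

  \begin{proof}[Proof of theorem \ref{main}:]
    By (R2) and (R3), $Y$ is linearly normal of codimension $k+1$, its secant variety fills the
    ambient space, and two general points of it lie on a conic.

    Suppose $Y$ is not prime. By \cite{IRconic}, Theorem 2.2, it is then one of the following:
    \begin{itemize}
      \item a quadratic Veronese variety, or its projection from the span of a smaller one;
      \item a Segre variety $\PP^i \times \PP^j$;
      \item a hyperplane section of $\PP^i \times \PP^j$ with $i,j \ge 2$.
    \end{itemize}
    The ambient dimension is at most $2\dim Y$, and $\Sec(\PP^2 \times \PP^2) \ne \PP^8$. This
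    leaves only $\PP^1 \times \PP^j$ and the projection of $v_2(\PP^j)$ from
    $\spn{v_2(\PP^{j-2})}$. The latter is a non-singular hyperplane section of
    $\PP^1 \times \PP^j$. In both cases $j = k+1 \ge 2$.

    Suppose $Y$ is prime. By (R1) its index is $\dim Y - k/2$. So $k$ is $2$ or $4$, by
    proposition \ref{bound}. If $k = 2$ then $Y$ is a del Pezzo manifold of degree $5$, hence a
    linear section of $\Gr(2,5)$ by Fujita \cite{Fujita}. If $k = 4$ then $Y$ is a prime Fano
    manifold of coindex three and genus $7$, hence a linear section of $\mathbb{S}_{10}$ by
    Mukai \cite{Mukai}.

    In every case proposition \ref{recognition} applies. The codimension of the section is the
    rank of $\mathcal{S}$ minus $\delta$.

    Conversely, take one of the listed sections and a general point of it, moved to $[1:0:0]$. Its
    variety of lines is a transverse section $\Sigma \cap \PP(T)$. Generic smoothness on the
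    exceptional divisor of the blow-up of $\PP(T)$ shows that $b|_{U_w}$ is non-degenerate for
    general $w$. So the tangential projection maps the section onto $W$, and its general fibre
    is a non-singular $\delta$-dimensional quadric of the form \eqref{equation_Qw}. By Terracini's
    lemma the secant defect is $\delta$. Thus the section is LQEL of type $\delta$, and by (R3) so
    are its isomorphic projections.
  \end{proof}

  A Severi variety is LQEL of type $n/2$ \cite{Zak}, so corollary \ref{numbers} contains Zak's
  restriction $n \in \{2,4,8,16\}$. The theorem also shows that a linearly normal LQEL manifold of
  type $\delta \ge 3$ is cut out by quadrics.

  We close by recording the earlier work nearest to ours:
  \begin{itemize}
    \item Russo \cite{Russo} introduced the passage from $X$ to $Y$, on which everything here
      rests, and classified LQEL manifolds with $\delta \ge n/2$.
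    \item Fu \cite{Fu} proved that $\delta \le 2[\log_2 n]+2$ and $\delta \le (n+8)/3$ unless $X$ is
      a quadric.
    \item Landsberg \cite{Landsberg} and Nash \cite{NashClifford} obtained dimension restrictions
      from Clifford modules. The matrix in lemma \ref{general_quadric} is a relative of these.
    \item Mok \cite{Mok} recognized Hermitian symmetric spaces, and Hwang and Li \cite{HL}
      symplectic Grassmannians, from their varieties of minimal rational tangents. Their results
      cover proposition \ref{recognition} for $G$ itself and for hyperplane sections of $\Gr(2,m)$.
    \item Fedorov \cite{Fedorov} recently combined a Chern character identity with \eqref{AC1} to
      classify manifolds whose dual variety is non-singular.
  \end{itemize}

\appendix

\section{Two general lemmas}
  The first is a variant of the negativity lemma that allows arbitrary covering families of curves.

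  \begin{lemma}\label{negativity}
    Let $f : Z \to Z'$ be a projective birational morphism of non-singular varieties, and let
    $\beta$ be a $\Q$-divisor on $Z$. Suppose that a general point of each exceptional prime
    divisor lies on a contracted curve $\Gamma$ with $\beta\cdot\Gamma = 0$. Then
    $\beta = f^*f_*\beta$.
  \end{lemma}
  \begin{proof}[Proof:]
    Write $\beta - f^*f_*\beta = \sum n_iE_i$. For a relatively ample $H$, the divisor
    $f^*f_*H - H = \sum a_iE_i$ is negative on every contracted curve. All $a_i$ are positive by
    \cite{KM}, Lemma 3.39. Suppose that $t = \max n_i/a_i$ is positive and is attained at $j$. The
    divisor $\sum(ta_i-n_i)E_i$ is effective and does not contain $E_j$. Yet it is negative on a
    curve $\Gamma$ through a general point of $E_j$, which is impossible. So all $n_i \le 0$. The same
    argument applies to $-\beta$.
  \end{proof}

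  The second is the weak Lefschetz theorem, in a form that needs no control of singularities.

  \begin{lemma}\label{lefschetz}
    Let $F$ be an irreducible projective variety of dimension at least $8$, and let $D \subset F$ be
    a closed subset with affine complement. Let $f : Z \to F$ be a morphism from a non-singular
    variety. Then for every $\gamma \in H^6(D,\Q)$, the class $f^*\gamma$ on $f^{-1}(D)$ extends to $Z$.
  \end{lemma}
  \begin{proof}[Proof:]
    Let $IC$ be the intersection complex of $F$, placed so that it restricts to $\Q$ on the
    non-singular locus. Artin's vanishing theorem (\cite{BBD}, \S 4.1) gives $H^7_c(F-D,IC) = 0$. So
    the image of $\gamma$ in $H^6(D,IC|_D)$ lifts to $H^6(F,IC)$. By \cite{BBFGK}, there is a morphism
    $f^*IC \to \Q_Z$ whose composition with the natural map $\Q_Z \to f^*IC$ is the identity. It
    carries the lift to the required extension.
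  \end{proof}

\begin{thebibliography}{99}
\bibitem{AC} C.~Araujo and A.-M.~Castravet, Polarized minimal families of rational curves and
  higher Fano manifolds, \emph{Amer. J. Math.} 134 (2012).
\bibitem{BBFGK} G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler, O.~Gabber and L.~Kaup, Rel\`evement de
  cycles alg\'ebriques et homomorphismes associ\'es en homologie d'intersection,
  \emph{Ann. of Math.} 141 (1995).
\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, Faisceaux pervers,
  \emph{Ast\'erisque} 100 (1982).
\bibitem{ESB} L.~Ein and N.~Shepherd-Barron, Some special Cremona transformations,
  \emph{Amer. J. Math.} 111 (1989).
\bibitem{Fedorov} T.~Fedorov, On dual varieties of smooth projective varieties, arXiv:2611.34498.
\bibitem{Fu} B.~Fu, Inductive characterizations of hyperquadrics, \emph{Math. Ann.} 340 (2008).
\bibitem{Fujita} T.~Fujita, \emph{Classification theories of polarized varieties},
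  Cambridge University Press, 1990.
\bibitem{HL} J.-M.~Hwang and Q.~Li, Characterizing symplectic Grassmannians by varieties of minimal
  rational tangents, \emph{J. Differential Geom.} 119 (2021).
\bibitem{IR} P.~Ionescu and F.~Russo, Varieties with quadratic entry locus, II,
  \emph{Compos. Math.} 144 (2008).
\bibitem{IRconic} P.~Ionescu and F.~Russo, Conic-connected manifolds,
  \emph{J. Reine Angew. Math.} 644 (2010).
\bibitem{Kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties},
  Cambridge University Press, 1998.
\bibitem{Landsberg} J.~M.~Landsberg, On degenerate secant and tangential varieties and local
  differential geometry, \emph{Duke Math. J.} 85 (1996).
\bibitem{LM} J.~M.~Landsberg and L.~Manivel, On the projective geometry of rational homogeneous
  varieties, \emph{Comment. Math. Helv.} 78 (2003).
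\bibitem{Mok} N.~Mok, Recognizing certain rational homogeneous manifolds of Picard number 1 from
  their varieties of minimal rational tangents, \emph{AMS/IP Stud. Adv. Math.} 42 (2008).
\bibitem{Mukai} S.~Mukai, Biregular classification of Fano 3-folds and Fano manifolds of coindex 3,
  \emph{Proc. Nat. Acad. Sci. USA} 86 (1989).
\bibitem{Nash} O.~Nash, K-theory, LQEL manifolds and Severi varieties, arXiv:1308.0949.
\bibitem{NashClifford} O.~Nash, A note on secant defective varieties and Clifford modules,
  arXiv:2306.09188.
\bibitem{Rogora} E.~Rogora, Varieties with many lines, \emph{Manuscripta Math.} 82 (1994).
\bibitem{Russo} F.~Russo, Varieties with quadratic entry locus, I, \emph{Math. Ann.} 344 (2009).
\bibitem{Zak} F.~L.~Zak, \emph{Tangents and secants of algebraic varieties},
  Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.
\end{thebibliography}
\end{document}
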